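# The Kobayashi conjecture in optimal degree for Zariski general hypersurfaces of large dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** There is an absolute constant $d_0$ such that, for $d\ge d_0$, a Zariski general hypersurface $X\subset\mathbb P^n$ of degree $d$ is Kobayashi hyperbolic if $d\ge 2n-2$, and has hyperbolically embedded complement if $d\ge 2n+1$. Both bounds are sharp. If $d\ge\max(d_0,1.999\,n)$, every entire curve in $X$ lies in the union of the lines of $X$.

## 1. Introduction

We work over $\mathbb C$. *General* means outside a proper Zariski closed subset. An *entire curve* is a nonconstant holomorphic map from $\mathbb C$.

**Theorem A.** *There is an absolute constant $d_0$ with the following property. Let $X\subset\mathbb P^n$ be a general hypersurface of degree $d\ge d_0$.*

1. *If $n\ge3$ and $d\ge 2n-2$, then $X$ is Kobayashi hyperbolic.*
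2. *If $n\ge2$ and $d\ge 2n+1$, then $\mathbb P^n\setminus X$ is hyperbolically embedded in $\mathbb P^n$.*

A hypersurface of degree at most $2n-3$ contains a line, and a general one of degree at most $2n$ meets some line in at most two points. So both bounds are sharp, and the Zariski open form of Kobayashi's two conjectures holds for all but finitely many pairs $(n,d)$.

Slightly below the hyperbolic range we obtain the Green–Griffiths–Lang conjecture, with the exact exceptional locus.

**Theorem B.** *Let $n\ge 3$ and $d\ge\max(d_0,1.999\,n)$. Every entire curve in a general hypersurface $X\subset\mathbb P^n$ of degree $d$ lies in the union of the lines of $X$.*

Our $d_0$ is enormous and we do not compute it. Small cases, such as quintic surfaces, are not covered.

### Previous results

Hyperbolicity of general hypersurfaces of high degree is due to Siu [Si] and Brotbek [Br]. The logarithmic case is due to Brotbek–Deng [BD]. In arbitrary dimension the best bound for general hypersurfaces was that of Bérczi–Kirwan [BK], of order $n^4$. No linear bound was known, even for the absence of rational curves. For surfaces, Xie–Zhao [XZ] passed from very general to general in degree at least $18$, and Cui–Hou–Liu–Xie [CHLX] reached degree $15$.

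In the optimal degrees, the recent preprint [KHC] proves hyperbolicity for *almost every* hypersurface and complement, with no restriction like $d\ge d_0$. A null set can be Zariski dense, so this leaves the Zariski open statement undecided. We use no result of [KHC].

### Method

Suppose that entire curves exist for a Zariski dense set of equations $F$. The curves need not deform with $F$, but the Zariski closure of their jets does. We study the slopes of its conormal bundle $N$ along one curve.

Jet differentials force the positive slopes of $N$ to add up to at least about $d-n$ per order of differentiation (§§4–5). Varying $F$ shows that they add up to at most about $n$, and to definitely less unless the curve lies on a moving line of small height (§§3 and 6).

The first estimate is a quantitative relative of Demailly's existence theorem [De]. The second is a jet version of the variational method of Clemens, Ein and Voisin [Vo], with lines playing the same role as in Clemens–Ran [ClR]. Combining jet differentials with variation of $F$ goes back to Siu. Comparing upper and lower bounds for the height of a moving space of functionals containing point evaluation is also the strategy of [KHC].

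### Reduction to one statement

Let $X=\{F=0\}$ be smooth. An entire curve has *type* $c=0$ if it lies in $X$, and *type* $c=1$ if it avoids $X$. A line is *special* for type $0$ if it lies in $X$, and for type $1$ if it meets $X$ in at most two points. An entire curve is *exceptional* if it lies in an algebraic curve of degree at most $d^n$, or in the Zariski closure of the union of the special lines.

**Theorem C.** *Let $n\ge2$ and $d\ge\max(d_0,1.999\,n)$. For general $F$, every entire curve of either type is exceptional.*

*Proof of Theorems A and B from Theorem C.* We use two results on very general $X$.

* If $n\geq 3$ and $d\ge(3n+2)/2$, every curve in $X$ that is not contained in the union of the lines has geometric genus at least $2$ [CoR].
* If $d\ge 2n+1$, the normalization of every rational curve not contained in $X$ has at least three points over $X$ [PR].

For curves of bounded degree, each statement fails on a constructible set of $F$, as in [XZ]. This set misses the very general point, so it is not Zariski dense. Theorem B follows.

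Take $d_0\ge4000$, so that $d\ge\max(d_0,2n-2)$ implies $d\ge1.999\,n$. A general $X$ of degree $d\ge2n-2$ has no lines, so Brody's theorem gives A(1). If $d\ge2n+1$, neither $X$ nor its complement contains an entire curve, and Green's theorem [Gr] gives A(2). ∎

We write $S_\delta$ for the space of forms of degree $\delta$ and $I_f(\delta)$ for those vanishing on an entire curve $f$. Put $H_f(\delta)=\dim S_\delta/I_f(\delta)$. This function is nondecreasing and submultiplicative.

## 2. Slopes along an entire curve

Fix an entire curve of type $c$, with characteristic function $T=T(r)$. We always compose it with $\exp$ first. This preserves its Zariski closure and gives $T(r)\ge \mathrm{const}\cdot r$ for large $r$.

Fix an ultrafilter on $[1,\infty)$ containing the complement of every set of finite logarithmic measure. Limits in $r$, and the symbols $O(T)$ and $o(T)$, refer to this ultrafilter. For a divisor $e$ on $\mathbb C$ put $[e]=\lim N(r,e)/T(r)$.

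The logarithmic derivative lemma gives $m(r,g'/g)=o(T)$ whenever $\log^+T(r,g)=o(T)$. Hence the meromorphic functions with $T(r,g)=O(T)$ form a field $K$, stable under $D=d/dz$.

**Lemma 2.1.** *The curve has a holomorphic lift $f=(f_0,\dots,f_n):\mathbb C\to\mathbb C^{n+1}\setminus0$ with $F(f)=c$ and $\log^+T(r,f_i)=o(T)$.*

*Proof.* Choose coordinates with $f_0(0)\ne0$. For $c=1$, divide any lift by a $d$-th root of $F(f)$. Then all $f_i$ lie in $K$.

For $c=0$ it suffices to construct $f_0$. Let $a_j$ be its prescribed zeros, ordered by modulus, and take the Weierstrass product whose $j$-th factor has genus $\lceil j^{1/4}\rceil$. By Borel's growth lemma we may assume $T(r(1+2T^{-1/8}))\le2T$. Then $|a_j|\ge r(1+T^{-1/8})$ for $j>T^2$.

On $|z|=r$, these factors contribute at most $\sum_j\exp(-j^{3/16}/2)=O(1)$ to $\log|f_0|$. The others contribute at most $T^2(Cr)^{2\sqrt T}$, whose logarithm is $o(T)$. ∎

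Fix such a lift. Then $f_i^{(j)}/f_0\in K$ and $m(r,|f^{(j)}|/|f|)=o(T)$.

A *bundle* is a holomorphic vector bundle on $\mathbb C$ with a continuous Hermitian metric and a $K$-structure on its meromorphic sections. We identify a $K$-subspace with the saturated subbundle that it spans. If $s\neq0$ is a $K$-rational section of $\det E$, put
$$\deg E=[\operatorname{div}s]-\lim\frac1{T}\int_0^{2\pi}\log\|s(re^{i\theta})\|\frac{d\theta}{2\pi}.$$
By Jensen's formula this does not depend on $s$. A subbundle $\Lambda$ of a trivial bundle has *height* $h(\Lambda)=-\deg\Lambda\ge0$. The line $\mathcal O(-1)$ spanned by $f$ has height $1$.

All our bundles are subquotients of trivial ones, up to changes of metric by factors $e^{O(T)}$. So the degrees of their subbundles are finite and bounded above. A map is *bounded* if it is $K$-linear, holomorphic, and its norm has proximity function $o(T)$. We need four standard facts; compare [CM].

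**(S1)** If $\varphi:E\to E'$ is bounded and generically bijective, then $\deg E'-\deg E\ge[\operatorname{div}\det\varphi]\ge0$. This follows from the definition. In particular, degree is supermodular on subbundles.

**(S2)** Every bundle has a Harder–Narasimhan (HN) filtration $E^{\ge w}$, $w\in\mathbb R$, and bounded maps respect these filtrations.

Indeed, take the largest rank in which the slopes of subbundles approach their supremum. Two subbundles of that rank with nearly maximal slope have a sum with nearly maximal slope, so they coincide. Thus a maximal destabilizing subbundle exists, and the usual construction applies.

**(S3)** The HN filtration of a tensor product is the tensor product of the HN filtrations. The same holds for symmetric and exterior powers.

We recall the argument of [RR]. It suffices to show that a line $\psi\subset\bigotimes E_i$, with $E_i$ semistable of slope $w_i$, has degree at most $\sum w_i$. By Kempf [Ke] and [RR], there are $K$-rational flags in the $E_i$, with graded pieces $G_{i1},G_{i2},\dots$ starting from the smallest subspace, and a nonzero map
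$$\psi^{\otimes e}\to\bigotimes_{i,j}(\det G_{ij})^{\otimes\lambda_{ij}},\qquad \lambda_{i1}\ge\lambda_{i2}\ge\cdots,\qquad \sum_j\lambda_{ij}\operatorname{rk}G_{ij}=e>0 .$$
It is a projection to a graded piece followed by a semi-invariant polynomial with constant coefficients, so it is bounded. Now (S1) and semistability give $e\deg\psi\le e\sum w_i$.

**(S4)** Let $E=\mathcal O(-1)^{a}\oplus\mathcal O^{b}$, trivialized by $f$ and $1$. Let $D$ act as $d/dz$ plus a constant matrix preserving the two summands. For every subbundle $G$, the induced map $D:G\to E/G$ is bounded. This is the logarithmic derivative lemma for the Plücker coordinates of $G$.

A $D$-stable subspace of a trivial bundle, with $D=d/dz$, is spanned by constant vectors. We call it *constant*.

## 3. Height inequalities

**Lemma 3.1.** *If $f$ is not exceptional, every two-dimensional subspace $\ell\subset K^{n+1}$ containing $f$ has $h(\ell)\ge1/(9d)$.*

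*Proof.* The binary form $F|_\ell$ is nonzero. Its roots $a_1,\dots,a_d\subset\ell$ are defined on a finite branched cover of $\mathbb C$. On covers we divide heights and counts by the degree of the cover. Since $F|_\ell$ is a bounded section of $\bigotimes(\ell/a_i)^*$,
$$\sum h(a_i)\le d\,h(\ell).$$
For type $0$, the point $f$ is a root, and we are done.

For type $1$ there are three distinct roots $a_1,a_2,a_3$. The cover defining one root ramifies only where two conjugates meet, and $[\operatorname{div}(a_i\wedge a_j)]\le h(a_i)+h(a_j)$. So its ramification count is at most $2d\,h(\ell)$. For the cover defining all three, it is at most $6d\,h(\ell)$.

Put $\chi=(f\wedge a_1)(a_3\wedge a_2)/((f\wedge a_2)(a_3\wedge a_1))$. As $f$ avoids $X$, the function $\chi$ takes the values $0,1,\infty$ only where two of the three roots meet. These points count at most $2d\,h(\ell)$. The second main theorem on branched covers [LC] bounds $h(\chi)$ by this count plus the ramification count, so $h(\chi)\le8d\,h(\ell)$.

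Finally, $f$ is proportional to $(a_3\wedge a_2)a_1-\chi\,(a_3\wedge a_1)a_2$. Hence $1\le h(\chi)+\sum_{i\le3}h(a_i)\le9d\,h(\ell)$. ∎

Let $v_\delta(y)\in S_\delta^*$ be evaluation at $y$. Forms act on $\bigoplus S_\delta^*$ by contraction, so that $P\,v_\delta(y)=P(y)v_{\delta-\deg P}(y)$.

**Proposition 3.2.** *Let $\Lambda\subset S_d^*\otimes K$ be a subbundle containing $D^jv_d(f)$ for $0\le j<\kappa$. Suppose that $\dim\Lambda\le R$ and $\dim(\Lambda+D\Lambda)/\Lambda\le s$. Let $\delta_0\ge1$.*

*(a) If $H_f(\delta_0)\ge R$, then $\kappa d-h(\Lambda)\le\kappa(s+2\delta_0)$.*

*(b) If $f$ is not exceptional, $R\ge\kappa$ and $H_f(\delta_0)>2(\delta_0+1)R$, then*
$$\kappa d-h(\Lambda)\le\kappa\Big(\frac{287}{288}s+\frac d{1152}+\delta_0\Big).$$

*Proof.* **Step 1: a generic hyperplane.** Take $\eta\in S_1$. Let $z_0$ run over the zeros of $\eta(f)$, and write $p=f(z_0)$. Almost every $\eta$ has the following properties.

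* **(H1)** The zeros are simple, and $[\operatorname{div}\eta(f)]=1$.
* **(H2)** For $\delta\ge\delta_0$, the vectors $v_\delta(p)$ span a space of dimension at least $H_f(\delta_0)/(\delta_0+1)$.
* **(H3)** For each subbundle of an $S_\delta^*$ constructed below, its fibre at $z_0$ contains $v_\delta(p)$ either for all $z_0$ or for none.

Property (H1) follows from Sard's theorem and the vanishing of the Valiron deficiency for almost every hyperplane.

It suffices to prove (H2) for $\delta=\delta_0$. If it failed on a set that is not null, we could choose $\delta_0+1$ offending forms satisfying (H1), with disjoint zero sets on $\mathbb C$. Some form in $S_{\delta_0}\setminus I_f(\delta_0)$ would vanish at all these zeros. This contradicts the first main theorem.

The subbundles in (H3) are obtained from $\Lambda$ and $\eta$ by linear algebra and differentiation. For general $\eta$ they are therefore specializations of meromorphic maps of $(z,\eta)$ to Grassmannians. The hypersurface $\{\eta(f(z))=0\}\subset\mathbb C\times S_1$ is smooth and connected, and its proper analytic subsets project to null sets of $S_1$. This gives (H3).

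**Step 2: descending the degree.** Put $\Lambda_\delta=\eta^{d-\delta}\Lambda$ and $M_\delta=\ker(\eta:\Lambda_\delta\to\Lambda_{\delta-1})$. Let $s_\delta=\dim(M_\delta+DM_\delta)/M_\delta$. The corresponding kernels for $\Lambda+D\Lambda$ contain $M_\delta+DM_\delta$. Hence
$$\sum\dim M_\delta\le R,\qquad\sum s_\delta\le s.$$
Let $e_\delta(z_0)$ be the minimum of $\kappa$ and the vanishing order at $z_0$ of the constant vector $v_\delta(p)$ in $S_\delta^*/M_\delta$. Thus $[e_\delta]\le\kappa$.

The holomorphic section $\sum_{j<\kappa}(z_0-z)^jD^jv_\delta(f)/j!$ of $\Lambda_\delta$ is congruent to $v_\delta(p)$ modulo $(z-z_0)^\kappa$. Since $\eta\, v_\delta(p)=0$, the determinant of $\eta:\Lambda_\delta/M_\delta\to\Lambda_{\delta-1}$ vanishes at $z_0$ to order at least $\kappa-e_\delta(z_0)$. By (S1),
$$h(\Lambda_\delta)\ge h(\Lambda_{\delta-1})+h(M_\delta)+\kappa-[e_\delta].$$
Summing gives
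$$\kappa d-h(\Lambda)\le\sum_{\delta=1}^d\big([e_\delta]-h(M_\delta)\big).\tag{1}$$

At most $s$ of the $M_\delta$ are nonconstant. If $\delta\ge\delta_0$, $M_\delta$ is constant and $e_\delta\ne0$, then (H2) and (H3) give $\dim M_\delta\ge H_f(\delta_0)/(\delta_0+1)$. In case (a) this happens at most $\delta_0+1$ times, which proves (a). In case (b) it never happens.

**Step 3: simple degrees.** Assume the hypotheses of (b), and put $\gamma=1/288$. Call $\delta\ge\delta_0$ *simple* if
$$s_\delta=1,\qquad[e_\delta]\ge\kappa/2,\qquad h(M_\delta)\le\gamma\kappa.$$
Any other $\delta\ge\delta_0$ contributes at most $(1-\gamma)\kappa s_\delta$ to (1). We will show that any three simple degrees $\delta>\delta'>\delta''$ satisfy $\delta-\delta''\le72\gamma d$. Then there are at most $72\gamma d+2$ simple degrees, and (1) gives (b).

First, $S_1M_\delta\subset M_{\delta-1}$ for every $\delta$. Indeed, let $u\in\Lambda$ satisfy $\eta^{j+1}u=0$, where $j=d-\delta$, and let $P\in S_1$. Since $\eta$ is general, $u$ deforms to first order in the kernel of $(\eta+tP)^{j+1}$. So $(j+1)P\eta^ju=-\eta^{j+1}\dot u$ for some $\dot u\in\Lambda$. Thus $P\eta^ju$ lies in $\Lambda_{\delta-1}$, and $\eta$ kills it.

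For simple $\delta$, put $M_\delta^0=M_\delta$ and $M_\delta^{i+1}=\{u\in M_\delta^i:Du\in M_\delta^i\}$. This chain ends at a constant space $M_\delta^{\rho_\delta}$. The quotients $G_\delta^i=M_\delta^i/M_\delta^{i+1}$, for $0\le i<\rho_\delta$, are lines, and $D$ induces nonzero bounded maps $G_\delta^{i+1}\to G_\delta^i$. By (H2) and (H3), every $v_\delta(p)$ lies in the fibre of $M_\delta$ at $z_0$, and none lies in $M_\delta^{\rho_\delta}$.

The spaces $\sum_{j\le i}D^jM_\delta$ grow by one dimension at each of the first $R$ steps. Otherwise $M_\delta$ would lie in a constant space of dimension at most $2R$, against (H2). Each new quotient has degree at least $\deg G_\delta^0$, by (S4). As heights are nonnegative, $R\deg G^0_\delta\le h(M_\delta)$. Therefore
$$\deg G_\delta^i\le\gamma\kappa/R,\qquad\sum_i\deg G_\delta^i=-h(M_\delta)\ge-\gamma\kappa.\tag{2}$$

**Step 4: finding a line.** Let $\delta>\delta'>\delta''$ be simple. The space $S_{\delta-\delta'}M_\delta$ is not contained in $M_{\delta'}^{\rho_{\delta'}}$, since the latter contains no $v_{\delta'}(p)$. Let $r$ be maximal with $S_{\delta-\delta'}M_\delta\subset M^r_{\delta'}$. Contraction commutes with $D$, so it induces maps
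$$S_{\delta-\delta'}\otimes G_\delta^i\to G_{\delta'}^{r+i}\qquad(0\le i<\rho_\delta)$$
that are compatible with $D$. The first is nonzero. Hence all are nonzero, and all are proportional to one functional $g_{\delta\delta'}\in S_{\delta-\delta'}^*\otimes K$.

Apply this to all three pairs. Composing gives $g_{\delta\delta''}(PP')=g_{\delta\delta'}(P)\,g_{\delta'\delta''}(P')$, up to a scalar. A form with a catalecticant of rank one is a pure power. So $g_{\delta\delta''}$ is proportional to $v_e(y)$, where $e=\delta-\delta''\ge2$ and $y\in\mathbb P^n(K)$. Since $\eta M_\delta=0$, we have $\eta(y)=0$, and so $y\ne f$.

Write $\rho=\rho_\delta\le R$, and now let $r$ be the shift for the pair $(\delta,\delta'')$. We have nonzero bounded maps $G_\delta^i\to G_{\delta''}^{r+i}\otimes y^{\otimes e}$. Let $\Delta$ be the sum of their zero divisors. By (S1) and (2),
$$\rho e\,h(y)+[\Delta]\le2\gamma\kappa.\tag{3}$$

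Let $o(z_0)$ be the order to which $y(z)$ agrees with the fixed point $p$ at $z_0$. Take a general $P\in S_e$ vanishing at $p$. The map
$$P:M_\delta/M_\delta^\rho\to M^r_{\delta''}/M^{r+\rho}_{\delta''}$$
is triangular, so its determinant has order $\rho\,o(z_0)+\Delta(z_0)$. It also kills, to order $e_\delta(z_0)$, a section that is nonzero at $z_0$, namely one approximating $v_\delta(p)$. Hence $e_\delta\le\rho\,o+\Delta$.

As $[e_\delta]\ge\kappa/2>[\Delta]$, we have $y(z_0)=p$ for some $z_0$, and by (H3) for all $z_0$. In particular $y$ is nonconstant. A nonconstant coordinate ratio of $y$ has ramification count at most $2h(y)$, so $[o]\le1+2h(y)$. With (3) this gives $\kappa/2\le\rho+4\gamma\kappa$. Thus $\rho\ge\kappa/4$ and $e\,h(y)\le8\gamma$.

Let $\ell$ be spanned by $f$ and $y$. They coincide at every $z_0$, so $h(\ell)\le1+h(y)-1=h(y)$. Lemma 3.1 now gives $e\le72\gamma d$. ∎

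## 4. Jet differentials

Fix the absolute constants
$$\beta=10^{-5},\qquad\tau=\beta/40,\qquad C_0=5/(\beta\tau),\qquad A=\lceil(1206\,C_0+1)/\beta\rceil,\qquad\delta_1=300A.$$
From now on $d$ is large in terms of these alone. Symbols such as $o(d)$ and $O(d)$ refer to $d\to\infty$, uniformly in all other data.

In §§4–5 we assume $2\le n\le0.51d$ and $d^{3/2}\le k\le d^A$. Put
$$L=\log k,\qquad\varepsilon=k^{-2},\qquad a=d\log(k/d)-(n+\beta d)L,$$
and assume $a\ge dL/100$.

Write $x(t)=x_0+x_1t+\dots+x_kt^k$ with $x_j\in\mathbb C^{n+1}$. Define
$$Y=\{x_0\ne0,\ F(x(t))\equiv F(x_0)\bmod t^{k+1}\},\qquad Y_c=Y\cap\{F(x_0)=c\}.$$
Both are smooth. Give $x_j$ degree $1$ and weight $j$. Functions on $Y$ of degree $b$ and weight at most $m$ form a vector bundle $E_m(b)$ on $\mathbb P^n$. Let $\Gamma_m(b)=H^0(E_m(b))$. For a sequence $(c_m)$ put
$$\langle c_m\rangle=\sum_me^{-\varepsilon m}c_m\Big/\sum_me^{-\varepsilon m}\operatorname{rk}E_m .$$

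**Lemma 4.1.** *If $b\ge-a/\varepsilon$, then $\langle\sum_{i>0}h^i(E_m(b))\rangle\le\varepsilon^{-n}k^{-\beta d/9}$. If also $b\le0$, then $\langle h^0(E_m(b))\rangle\le\varepsilon^{-n}k^d$, and this series converges uniformly in $F$.*

*Proof.* Let $Q$ be the cokernel of $dF:\mathcal O(1-d)\to\mathcal O^{n+1}$. The usual filtration of $E_m(b)$ has graded pieces $\bigotimes_{j=1}^k\operatorname{Sym}^{l_j}Q\otimes\mathcal O(b-\sum l_j)$, with $\sum jl_j\le m$. Decompose them into Schur powers $\mathbb S_\lambda Q\otimes\mathcal O(b-|\lambda|)$, where $\lambda_1\ge\dots\ge\lambda_n\ge0$. Weighting by rank and by $e^{-\varepsilon m}$ makes $\lambda$ a random partition. Taking characters,
$$\mathbb E\,\frac{s_\lambda(y_1,\dots,y_n)}{s_\lambda(1,\dots,1)}=\prod_{i=1}^n\prod_{j=1}^k\frac{1-e^{-\varepsilon j}}{1-y_ie^{-\varepsilon j}}.\tag{4}$$

*Cohomology of one piece.* The gradient of $F$ is a finite map $\phi:\mathbb P^n\to\mathbb P^n$ with $Q=\phi^*(T_{\mathbb P^n}(-1))$. The partial derivatives form a regular sequence. So $\phi_*\mathcal O(b')$ is a sum of $(d-1)^n$ line bundles $\mathcal O(t)$, with $0\le b'/(d-1)-t<n+1$.

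By Bott's theorem, the total cohomology of $\mathbb S_\lambda(T_{\mathbb P^n}(-1))(t)$ has dimension
$$s_\lambda(1,\dots,1)\prod_i|\lambda_i+t+n+1-i|\,/\,n!,$$
and it lies in degree $0$ if $\lambda_n+t\ge0$. Apply this with $b'=b-|\lambda|$. A piece can have higher cohomology only if $(d-1)\lambda_n+b'<(n+1)d$, which implies
$$(d-1)\varepsilon\lambda_n-\varepsilon|\lambda|<a+1.\tag{5}$$
If it has higher cohomology, or if $b\le0$, its total cohomology divided by its rank is at most $\varepsilon^{-n}W$, where
$$W=(2d\,\varepsilon|\lambda|/n+dL)^n/n!.$$

By (4), $\mathbb E\,e^{\varepsilon|\lambda|/2}\le\prod_j(1-\frac1{2j})^{-n}\le(2\sqrt k)^n$. So the $2n$-th moment of $\varepsilon|\lambda|$ is at most $(CnL)^{2n}$, and
$$(\mathbb EW^2)^{1/2}\le(C'dL)^n/n!\le(C'L)^ne^d=k^{o(d)}.$$
This proves the claim on $h^0$. By Cauchy–Schwarz, it remains to show that (5) has probability at most $k^{-\beta d/4+o(d)}$.

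*Probability of (5).* The event $\varepsilon|\lambda|\ge(n+\beta d/2)L$ has probability at most $2^nk^{-\beta d/4}$. Outside it, (5) implies
$$\varepsilon|\lambda|\le dL,\qquad\varepsilon\lambda_n\le\log(k/d)-\beta L/3.\tag{6}$$
The Weyl character formula (see [GP]) and the Hermite–Genocchi formula for divided differences give
$$\frac{s_\lambda(y,1,\dots,1)}{s_\lambda(1,\dots,1)}=\Big(\frac{\log y}{y-1}\Big)^{n-1}\int y^{\sum t_i(\lambda_i+n-i)}\,dt,$$
where $dt$ is the uniform probability measure on the simplex $\sum t_i=1$.

Take $y=e^{-\varepsilon\theta}$ with $\theta=\lceil dL^2\rceil$, and integrate only over $1-t_n\le1/(2\theta dL)$. On the event (6), the ratio is at least
$$e^{-1}(2\theta dL)^{-n}(d\,k^{\beta/3-1})^\theta.$$
By (4), its expectation is at most $e^{k\varepsilon\theta}\prod_j\frac j{j+\theta}\le e(\theta/k)^\theta$. So (6) has probability at most
$$e^2(2\theta dL)^n\big(\theta/(d\,k^{\beta/3})\big)^\theta\le k^{-d}.\qquad∎$$

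The *jet curve* of $f$ is the map $\mathbb C\to Y_c$ given by $x_j=f^{(j)}/j!$. The *multiplicity* of $\sigma\in\Gamma_m(b)$ is that of $\sigma|_{Y_c}$ at a general point of the jet curve. For a subspace $G$, let $G^\mu$ consist of the elements of multiplicity at least $\mu$. Define
$$Z(G)=\sum_{\mu\ge0}e^{-\tau\varepsilon\mu}\dim G^\mu/G^{\mu+1},\qquad Z_b=\langle Z(\Gamma_m(b))\rangle .$$
The number $Z(G)$ is a weighted average of the numbers $\dim G/G^{\mu+1}$. So $Z$ is monotone, subadditive and at most the dimension. Multiplication by a general linear form shows that $Z_b$ is nondecreasing in $b$.

Suppose we are given $P_0,\dots,P_n\in S_{\delta_1}$ without common zero, such that $P_i\in I_f(\delta_1)$ for $i\ge q$. The value $q=n+1$ is allowed. Put
$$\nu=\lceil3/(\tau\varepsilon)\rceil,\qquad b_0=\lceil-a/\varepsilon\rceil+n\delta_1\nu,\qquad b_1=b_0+n\delta_1\nu .$$
Then $-\varepsilon b_1=a-O(d)>0$.

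**Lemma 4.2.** *We have $Z_{b_1}\ge\varepsilon^{-n}k^{-\beta d/15}$. Moreover $Z_b\le d^{4(q+2)}Z_{b_1}$ for all $b\le b_1+d^3/\varepsilon$.*

*Proof.* Let $y_1,\dots,y_n$ be linear forms cutting out a point $f(z_0)$, and put $J=(y_1^\nu,\dots,y_n^\nu)$. By the Koszul complex and Lemma 4.1, the cokernel of $\Gamma_m(b_1)\to E_m(b_1)\otimes\mathcal O/J$ has average dimension at most $2^n\varepsilon^{-n}k^{-\beta d/9}$.

Near $f(z_0)$, the bundle $E_m$ consists of the polynomials of weight at most $m$ in variables $u$, with $n$ variables of each weight $1,\dots,k$. Let $u_0$ be their value at the jet of $f$ at $z_0$. Reduce the target modulo $(u-u_0)^{\mu_0}$, where $\mu_0=\lceil2dL/\varepsilon\rceil$, and also modulo $F$ if $c=0$.

The mean degree of a monomial in $u$ is at most $n(L+1)/\varepsilon\le\mu_0/2$, so on average at least half of the monomials survive. If $c=0$, then $F^{n\nu}\in J$, so $\dim\mathcal O/(J,F)\ge\nu^{n-1}/n$. A section with nonzero image in the reduced target has multiplicity less than $n\nu+\mu_0$. Hence
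$$Z_{b_1}\ge e^{-\tau\varepsilon(n\nu+\mu_0)}\Big(\frac{\nu^{n-1}}{2n}-2^n\varepsilon^{-n}k^{-\beta d/9}\Big)\ge\varepsilon^{-n}k^{-\beta d/20-o(d)}.$$

For the second claim, put $g_i=P_i^\nu$ and $G_r=\Gamma_m(b_0+r\delta_1\nu)$. The Koszul complex of the $g_i$ gives $G_{r+1}=\sum g_iG_r+V_{r+1}$, with $\langle\dim V_{r+1}\rangle\le2^{n+1}\varepsilon^{-n}k^{-\beta d/9}$. So for $r=n+d^3$,
$$G_r=\sum_{|\alpha|=r}g^\alpha G_0+\sum_{j=1}^r\ \sum_{|\alpha|=r-j}g^\alpha V_j .$$
Let $t=\sum_{i\ge q}\alpha_i$. Multiplication by $g^\alpha$ multiplies $Z$ by at most $e^{-3t}$.

In the first sum, the terms with $t\le n$ lie in at most $(r+1)^q$ spaces of the form $g^{\alpha'}G_n$. For each $t>n$ there are at most $(r+1)^q4^t$ terms, and $\sum_{t>n}4^te^{-3t}\le1$. In the second sum, $\sum_\alpha e^{-3t}\le(r+1)^q2^{n+1}$ for each $j$. Therefore
$$\langle Z(G_r)\rangle\le(r+1)^{q+1}\big(2Z_{b_1}+4^{n+1}\varepsilon^{-n}k^{-\beta d/9}\big)\le d^{4(q+2)}Z_{b_1}.\qquad∎$$

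Put $\mu_1=d^2/\varepsilon$. By Lemma 4.1, multiplicities above $\mu_1$ contribute at most $e^{-\tau d^2}\varepsilon^{-n}k^d$ to $Z_{b_1}$. So we can fix $m_1$, independent of $F$ and $f$, such that the terms with $m\le m_1$ and $\mu\le\mu_1$ contribute at least $Z_{b_1}/2$.

## 5. A lower bound for conormal slopes

Let $N$ be a bundle with a $K$-linear injection into the cotangent bundle of $Y_c$ along the jet curve. An element has *order* at most $j$ if it is a combination of $dx_0,\dots,dx_j$. Assume:

$(*)$ If $\sigma\in\Gamma_{m_1}(b_1)$ has multiplicity $\mu\le\mu_1$, then its leading form along the jet curve comes from a bounded section of $\operatorname{Sym}^\mu N\otimes\mathcal O(b_1)$.

A *weighted basis* consists of a $K$-basis $(e_i)$ of $N$ adapted to the order filtration, real weights $w_i\ge0$, and a monomial order. We require that every subbundle $G\subset\operatorname{Sym}^\mu N$ satisfy
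$$\deg G\le\sum_{\alpha\in\operatorname{LM}(G)}w\cdot\alpha,\tag{7}$$
where $\operatorname{LM}(G)$ is the set of exponents of leading monomials of elements of $G$. Write $j_i$ for the order of $e_i$.

For example, take a basis adapted to both the order filtration and the HN filtration, and let $w_i$ be the positive part of the HN slope of $e_i$. The wedge product of the leading monomials occurs in the Plücker vector of $G$. So (7) follows from (S3), for any monomial order. We call this an *HN basis*.

**Proposition 5.1.** *Under $(*)$, every weighted basis satisfies*
$$a-\beta dL\le(1+2\beta)\sum_i\frac{w_i}{j_i+\tau}+C_0(q+2)(\log d)\max_i\frac{w_i}{j_i+1}.$$

*Proof.* Fix a general $z_0\in\mathbb C$. For $m\le m_1$ and $\mu\le\mu_1$, regard $I=\Gamma_m(b_1)^\mu/\Gamma_m(b_1)^{\mu+1}$ as a space of sections of $\operatorname{Sym}^\mu N(b_1)$. The *leading term* $(z-z_0)^ie^\alpha$ of a section is found by taking first the lowest power of $z-z_0$ and then the leading monomial. There are exactly $\dim I$ distinct leading terms.

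Give each of them mass proportional to $e^{-\varepsilon m-\tau\varepsilon\mu}$, as $m$ and $\mu$ vary. This makes $\alpha$ a random vector.

**Step 1: $\mathbb E(w\cdot\alpha)\ge-b_1$.** This is a Wronskian argument. Let $I^0$ be the trivial bundle with fibre $I$, and let $I^1$ be the kernel of evaluation. For $i\ge1$ put $I^{i+1}=\{v\in I^i:Dv\in I^i\}$. The intersection of the $I^i$ is constant and is killed by evaluation, so it is zero.

By (S4) and $(*)$, applying $D^i$ and then evaluating gives a bounded generic isomorphism $I^i/I^{i+1}\to G^i(b_1)$, for a subbundle $G^i\subset\operatorname{Sym}^\mu N$. Hence $\sum_i\deg G^i\ge-b_1\dim I$.

At the general point $z_0$, the fibre of $I^i$ consists of the sections vanishing to order at least $i$. The fibre of $G^i$ consists of their $i$-th Taylor coefficients. So the leading terms are indexed by the sets $\operatorname{LM}(G^i)$, and (7) proves the claim.

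**Step 2: a tail bound.** Put $\rho_i=e^{-\varepsilon(j_i+\tau)}$. We claim that for every multi-index $\zeta$,
$$\operatorname{Prob}(\alpha_i\ge\zeta_i\text{ for all }i)\le d^{5(q+2)}\prod_i\rho_i^{\zeta_i}.\tag{8}$$

Write $F_i$ for the partial derivatives, and say $F_0(f(z_0))\ne0$. The variations $t^j(F_0\partial_i-F_i\partial_0)(x(t))$ define vector fields on $Y$ tangent to $Y_c$. They lower weight by $j$ and raise degree by $d-2$. Those with $j\ge j_0$ span, at the jet of $f$ at $z_0$, the tangent vectors of $Y_c$ killed by $dx_0,\dots,dx_{j_0-1}$.

Since the basis is adapted to the order filtration, there are constant combinations $\xi_i$ of these fields that are dual to the $e_i$ at $z_0$ and map $\Gamma_m(b)$ to $\Gamma_{m-j_i}(b+d-2)$.

Suppose $\sigma$ has multiplicity $\mu$ and leading term $(z-z_0)^ie^\alpha$, with $\alpha\ge\zeta$. Then $\xi^\zeta\sigma$ has multiplicity $\mu-|\zeta|$ and leading term $(z-z_0)^ie^{\alpha-\zeta}$, up to a nonzero constant. It lies in $\Gamma_{m-\sum j_i\zeta_i}(b)$, where $b=b_1+|\zeta|(d-2)\le b_1+d^3/\varepsilon$.

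Distinct leading terms remain distinct, so the resulting leading forms are independent. Hence the terms with $\alpha\ge\zeta$ contribute at most $Z_b\prod\rho_i^{\zeta_i}$ to $Z_{b_1}$. The total mass is at least $Z_{b_1}/2$, so Lemma 4.2 gives (8).

**Step 3: conclusion.** By Step 1, some $w_i$ is positive. Put $\theta=\beta/\max_i(w_i/(j_i+\tau))$. The function $e^{\varepsilon\theta\,w\cdot\alpha}$ is a nonnegative combination of the indicator functions in (8). Comparing with independent geometric variables gives
$$\mathbb E\,e^{\varepsilon\theta\,w\cdot\alpha}\le d^{5(q+2)}\prod_i\frac{1-\rho_i}{1-\rho_ie^{\varepsilon\theta w_i}}\le d^{5(q+2)}\prod_i\Big(1-\frac{\theta w_i}{j_i+\tau}\Big)^{-1}.$$
By Jensen's inequality and Step 1, the logarithm of the left side is at least $-\theta\varepsilon b_1\ge\theta(a-\beta dL)$. Divide by $\theta$, using $-\log(1-x)\le(1+2\beta)x$ for $0\le x\le\beta$ and $j_i+\tau\ge\tau(j_i+1)$. ∎

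## 6. Proof of Theorem C

Suppose the theorem fails for a large $d\ge1.999\,n$. Then there is a set $\mathcal C$ of pairs $(F,f)$, with $f$ nonexceptional of a fixed type $c$, whose equations $F$ are smooth and Zariski dense in $S_d$. If $\mathcal C$ is split into finitely many parts, one part is still dense. So we may assume that $H_f(\delta)$ is independent of $f$ for $\delta\le d$.

Let $V$ be a component of the zero locus of $I_f(d)$ containing $f$. It has degree at most $d^n$, so $p=\dim V\ge2$. Its Hilbert function equals $H_f$ up to degree $d$. A nondegenerate $p$-fold in $\mathbb P^{h-1}$ has Hilbert function at least that of a variety of minimal degree, namely $\binom{e+p}p+(h-1-p)\binom{e+p-1}p\ge e^2h/6$. Applied to the Veronese image of $V$, this gives
$$H_f(e\delta_1)\ge e^2H_f(\delta_1)/6\qquad(e\delta_1\le d).\tag{9}$$

### 6.1. Two cases

In each case we choose a jet order $k$, a number $l$ of further derivatives, and forms $P_i$ as in §4.

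**Case I: $H_f(\delta_1)\ge d^{3A}$.** By submultiplicativity, $H_f(300)\ge d^3$. Take $k=d^A$, $l=dk$, $q=n+1$, and any $P_i$ without common zero.

**Case II: $H_f(\delta_1)<d^{3A}=d^{\delta_1/100}$.** If $H_f(1)\ge\sqrt d$, take $k=\lceil d^{2.4}\rceil$.

If $H_f(1)<\sqrt d$, take $k=\lceil d^{1.5}\rceil$ and first lower the dimension. Put $n'=\min(n,2H_f(1))$. By Bertini's theorem and a dimension count along the span of $f$, a general $\mathbb P^{n'}$ containing $f$ meets $X$ transversally. Parametrize it and restrict $F$ to it. The original equations were dense, and the linear maps depend on $(n+1)(n'+1)$ parameters. So the closure of the restricted equations has a component of codimension at most $(n+1)(n'+1)\le3d\,H_f(1)$. Keep the pairs in this component, and rename $n'$ as $n$. The function $H_f$ is unchanged.

In both subcases take $l=k+1$ and $q=\min(n+1,\lceil\delta_1d^{1/100}\rceil)$. Take $P_q,\dots,P_n$ general in $I_f(\delta_1)$, and the other $P_i$ general in $S_{\delta_1}$.

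If $q\le n$, then $H_f(\delta_1)<\binom{q+\delta_1}{\delta_1}$. So the zero locus of $I_f(\delta_1)$ has dimension less than $q$, and the $P_i$ have no common zero.

Moreover, $dP_q,\dots,dP_n$ are independent along $f$. Otherwise there are $q+1$ coordinates whose differentials span a space meeting the span of $\{dP(f):P\in I_f(\delta_1)\}$ trivially. Take a nonzero form of least degree in these coordinates that vanishes on $f$. Its degree is at most $\delta_1$, and its differential along $f$ is nonzero. Multiplying it by a power of a general linear form gives a contradiction.

In all cases $a\ge0.07\,dL$, so §§4–5 apply.

### 6.2. Choosing one curve

Let $B\subset S_d$ be the closure of the equations in $\mathcal C$; it is irreducible. Shrink $B$ so that it is smooth, its members are smooth, and the spaces $\Gamma_{m_1}(b_1)$ form a vector bundle on it, compatibly with base change.

To each pair attach a parameter $\pi$, consisting of $F$, the $P_i$, and the flag $(\Gamma_{m_1}(b_1)^\mu)_{\mu\le\mu_1}$. Let $\mathcal P$ be an irreducible component of the Zariski closure of these parameters that dominates $B$. Shrink it to be affine and smooth over $B$, and discard the pairs outside it.

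For $r\ge0$, let $\mathcal W_r\subset\mathcal P\times(\mathbb C^{n+1})^{r+1}$ be the Zariski closure of the $r$-jet curves of the remaining pairs. If $c=0$, include their scalar multiples. These curves are dense in $\mathcal W_r$. So by generic smoothness we can fix one pair $(F,f)$, with parameter $\pi$, such that $\mathcal W_k\to\mathcal P$ and $\mathcal W_{k+l}\to\mathcal P$ are both smooth at general points of its jet curves.

Consider the tangent vectors to $\mathcal P$ at $\pi$ whose variations $\dot P_i$ lie in $I_f(\delta_1)$ for $i\ge q$. Choose a subspace $\Theta$ of them that maps isomorphically onto their image in $S_d$, and identify it with that image. Its codimension $R_0$ in $S_d$ satisfies
$$R_0=0\ \text{ in Case I},\qquad R_0\le4d\,H_f(\delta_1)\ \text{ in Case II}.$$

### 6.3. The conormal bundle

Put $\mathcal E_r=\Theta^*\oplus\bigoplus_{j\le r}\mathcal O(-1)^{n+1}$. The $j$-th summand has frame $dx_j$, of norm $|f|$. Let $D$ differentiate coefficients and send $dx_j$ to $(j+1)dx_{j+1}$.

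The total differential of $F(x_0)$ has $\Theta^*$-component $v_d(f)|_\Theta$. It and its first $r$ derivatives span a subbundle $J_r\subset\mathcal E_r$. Put $\Omega_r=\mathcal E_r/J_r$.

These generators form a triangular system. Its diagonal entries are nonzero multiples of $dF(f)$, which has norm comparable to $|f|^d$ because $X$ is smooth. By Lemma 2.1, the other entries have norm at most $|f|^d$ times a factor with proximity function $o(T)$. It follows that
$$\deg J_r=-(r+1)d.$$
It also follows that, up to isomorphisms bounded in both directions, $\Omega_{r-1}$ is a subbundle of $\Omega_r$ with quotient $f^*Q(-1)$. In particular, all subbundles of $\Omega_r/\Omega_j$ have slope at most $d$. On these graded pieces $D$ acts as multiplication by a nonzero integer.

Let $\tilde N_r\subset\mathcal E_r$ be spanned by the differentials of the equations of $\mathcal W_r$. It is $K$-rational, since the ideal is homogeneous if $c=0$ and $f_i\in K$ if $c=1$. It contains $J_r$, and $D\tilde N_r\subset\tilde N_{r+1}$.

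Smoothness over $\mathcal P$ gives $\tilde N_{k+l}\cap\Theta^*=0$. So $\tilde N_{k+l}\cap\mathcal E_r$ has rank at most $(n+1)(r+1)$ for $r\le k+l$. It contains the independent elements $D^jdP_i$, for $i\ge q$ and $j\le r$, whose $\Theta^*$-components vanish. Therefore
$$\text{the projection of }\tilde N_{k+l}\cap\mathcal E_r\text{ to }\Theta^*\text{ has rank at most }q(r+1).\tag{10}$$

Put $N=\tilde N_k/J_k\subset\Omega_k$. It injects into $\Omega_k/\Theta^*$, which is the cotangent bundle of $Y_c$ along the jet curve.

**Lemma 6.1.** *The bundle $N$ satisfies $(*)$.*

*Proof.* Let $\sigma$ have multiplicity $\mu\le\mu_1$. Extend it to a section $\tilde\sigma$ of the $\mu$-th step of the universal flag over $\mathcal P$. This is a function on the total space of the varieties $Y_c$.

It has fibrewise multiplicity at least $\mu$ along every jet curve in $\mathcal C$, hence along $\mathcal W_k$. Where $\mathcal W_k\to\mathcal P$ is smooth, this means that $\tilde\sigma$ lies in the $\mu$-th power of the ideal of $\mathcal W_k$. So $\tilde\sigma$ vanishes to order $\mu$ on the total space along our whole jet curve. Its term of order $\mu$, restricted to $\Theta$ in the parameter directions, is a holomorphic section of $\operatorname{Sym}^\mu\Omega_k$. It lies in $\operatorname{Sym}^\mu N$ and lifts the leading form of $\sigma$.

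To estimate it, use homogeneity to rescale to $|x_0|=1$. The level sets of $F$ are uniformly smooth along this sphere, and $\tilde\sigma$ is polynomial in $x_1,\dots,x_k$. So the norm is at most $|f|^{b_1}$ times a polynomial in the $|f^{(j)}|/|f|$. Hence the term is a bounded section of $\operatorname{Sym}^\mu N\otimes\mathcal O(b_1)$. ∎

### 6.4. Upper bounds for the slopes

Let $G\subset N\cap\Omega_r$, where $r\le k$, and let $1\le l'\le l$. Put
$$G[l']=\sum_{i\le l'}D^iG\subset\Omega_{r+l'},\qquad\kappa=r+l'+1.$$
Take the preimage of $G[l']$ in $\mathcal E_{r+l'}$ and project it to $\Theta^*$. Let $\Lambda\subset S_d^*\otimes K$ be the preimage of this projection. It contains $D^jv_d(f)$ for $j<\kappa$.

The kernel of the projection lies in a sum of copies of $\mathcal O(-1)$, so it has degree at most $0$. Hence
$$\deg G[l']\le\kappa d-h(\Lambda).\tag{11}$$

The space $\Lambda$ is obtained by applying the operation $\Lambda\mapsto\Lambda+D\Lambda$ a total of $l'$ times. The successive gains in dimension are nonincreasing. With (10), this gives
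$$\dim\Lambda\le R_0+q\kappa,\qquad\dim(\Lambda+D\Lambda)/\Lambda\le\frac{\min(q\kappa,\ \operatorname{rk}G[l']+\kappa)}{l'}.\tag{12}$$

Put $r_j(G)=\operatorname{rk}\,(G\cap\Omega_j)/(G\cap\Omega_{j-1})$, with $\Omega_{-1}=\Theta^*$. The action of $D$ on graded pieces gives $\operatorname{rk}G[l']\ge(l'+1)r_j(G)$ for each $j$. By (S4), if all HN slopes of $G$ are at least $w$, then so are those of $G[l']$.

Let $W_j=\int_0^\infty r_j(N^{\ge w})\,dw$. This is the total weight of the vectors of order $j$ in an HN basis. The last two remarks give
$$(l+1)W_j\le\int_0^\infty\operatorname{rk}\big(N^{\ge w}[l]\big)\,dw\le\deg N^{\ge0}[l].\tag{13}$$

### 6.5. Case II is impossible

Take $G=N^{\ge0}$ and $l'=l$, so that $\kappa=2l$. Put $\delta_0=\delta_1\lceil d^{0.98}\rceil$. By (9), $H_f(\delta_0)\ge d^{1.96}H_f(\delta_1)/6$.

This exceeds $R_0+q\kappa$. Indeed, $R_0\le4d\,H_f(\delta_1)$. In the first subcase $q\kappa=O(d^{2.41})$ and $H_f(\delta_1)\ge\sqrt d$. In the second, $q\kappa=O(d^{1.51})$.

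So Proposition 3.2(a) applies with $s=2q$. By (11) and (13), $W_j=O(d^{0.98})$ for every $j$. For an HN basis, Proposition 5.1 then reads
$$0.06\,dL\le O(d^{0.98}L)+O(d^{0.99}\log d),$$
which is false for large $d$.

### 6.6. Case I is impossible

Take $G=N^{\ge0}$ and $l'=l=dk$. By (12), Proposition 3.2(b) applies with $R=(n+1)\kappa\le d^{A+2}$, $s=n+3$ and $\delta_0=\delta_1$. So (11) and (13) give
$$W_j\le\frac{287}{288}n+\frac d{1152}+O(1).\tag{14}$$
It remains to control the last term in Proposition 5.1. For this we need a bound on $\max w_i/(j_i+1)$ that does not depend on $A$.

**Individual slopes.** Let $0\ne G\subset N\cap\Omega_r$ have all HN slopes at least $w\ge3$. Take $l'=r+1$ and put $\rho=\operatorname{rk}G[l']$. If $H_f(\delta_0)\ge2(n+1)(r+1)$, then (11), (12) and Proposition 3.2(a) give $w\rho\le2\rho+4l'(\delta_0+1)$. Hence
$$(w-2)\,r_j(G)\le4(\delta_0+1)\qquad\text{for all }j.$$
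We may take $\delta_0=\delta_1$ for $r=k$, and $\delta_0=300$ for $r=d$. Put $C_1=4\delta_1+6$, $U=N^{\ge3}$ and $U_0=U\cap\Omega_d$. We obtain:

* all subbundles of $U$ have slope at most $C_1$, and $r_j(U)\le C_1$ for all $j$;
* all subbundles of $U_0$ have slope at most $1206$.

**A change of metric.** Let $U'$ be $U$ with the norm multiplied by $e^{-dT(|z|)}$ on $U_0$ and unchanged on its orthogonal complement. This raises slopes in $U_0$ by $d$. It does not change $U/U_0$, whose subbundles have slope at most $d$.

So the HN slopes $w_i'$ of $U'$ are at most $d+1206$. The degree of any subbundle rises by at most $d\operatorname{rk}U_0$. Therefore
$$\sum_i(w_i'-C_1)^+\le C_1d(d+1).\tag{15}$$

**A weighted basis.** Choose bases of $U'$ and $N/U$, each adapted to its HN filtration and its order filtration. Lift the second basis to $N$, preserving orders. Assign weights as follows:

* $w_i=1206$ for the vectors in $U_0$;
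* $w_i=(w_i')^+$ for the other vectors in $U$;
* $w_i$ is the positive part of the HN slope for the vectors lifted from $N/U$.

Choose the monomial order that selects first the least degree in $U$, then the least degree in $U_0$, and then breaks ties lexicographically.

We check (7). Grading a subbundle $G\subset\operatorname{Sym}^\mu N$ by the degree in $U$ gives $\operatorname{gr}G\subset\operatorname{Sym}^\mu(U\oplus N/U)$. It has the same leading monomials, and $\deg\operatorname{gr}G\ge\deg G$ by (S1).

Let $t$ be the total degree in $U_0$ of these monomials. Every term of the Plücker vector of $\operatorname{gr}G$ has degree at least $t$ in $U_0$. So replacing $U$ by $U'$ raises $\deg\operatorname{gr}G$ by at least $dt$. By (S3), the new degree is at most the sum of the HN slopes of the leading monomials in $\operatorname{Sym}^\mu(U'\oplus N/U)$. Subtracting $dt$ and using $w_i'-d\le1206$ gives (7).

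**Conclusion.** For this basis, $\max_iw_i/(j_i+1)\le1206$. By (15) and $r_j(U)\le C_1$, the vectors in $U$ contribute $O(d)$ to $\sum w_i/(j_i+\tau)$. The others contribute at most $(L+O(1))\max_jW_j$.

Divide the inequality of Proposition 5.1 by $L=A\log d$, and use (14) and $q+2\le d$:
$$\Big(1-\frac1A-2\beta\Big)d-n\le(1+2\beta)\Big(\frac{287}{288}n+\frac d{1152}\Big)+\frac{1206\,C_0}A\,d+o(d).$$
By the choice of $A$, and since $n\le d/1.999$, this implies
$$1\le\frac{575}{288\cdot1.999}+\frac1{1152}+5\beta+o(1)<0.9997+o(1).$$
This is false for large $d$. Theorem C follows, and with it Theorems A and B. ∎
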